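\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\esp}{\mathbb E}
\newcommand{\pro}{\mathbb P}
\newcommand{\car}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\title[Poisson statistics for critical Erd\H{o}s--R\'enyi graphs]{The threshold for Poisson statistics in the spectrum of critical Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Near an energy $E>2$, the rescaled adjacency matrix of the Erd\H{o}s--R\'enyi graph of mean degree $b\log N$ has $N^{\rho(E)+o(1)}$ eigenvalues, for an explicit exponent $\rho(E)$. We show that the local eigenvalue statistics are Poissonian at every energy where $0<\rho(E)<1/2$, and we compute their intensity. When $\rho(E)>1/2$, we show that the levels repel and that the Poisson law fails. This confirms the threshold predicted by M.~Tarzia. Poisson statistics were previously known only at the spectral edge.
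\vskip.3cm\noindent\textsc{R\'esum\'e.}
Pr\`es d'une \'energie $E>2$, la matrice d'adjacence renormalis\'ee du graphe d'Erd\H{o}s--R\'enyi de degr\'e moyen $b\log N$ poss\`ede $N^{\rho(E)+o(1)}$ valeurs propres. Nous montrons que leurs statistiques locales sont poissonniennes si $0<\rho(E)<1/2$, et que les niveaux se repoussent si $\rho(E)>1/2$.
\end{abstract}
\setcounter{section}{-1}
\maketitle

\section{Introduction}
On the vertex set $[N]=\{1,\dots,N\}$, consider the random graph $\G$ whose edges are present independently with probability $p=d/N$, and the matrix
\[
H=A/\sqrt d,
\]
where
\begin{itemize}
\item $A$ is the adjacency matrix of $\G$;
\item $d=b\log N$, with $b$ fixed and $0<b<b_*:=1/(2\log2-1)$.
\end{itemize}
Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$. Set $I(a)=a\log a-a+1$ and, for $E>2$,
\begin{equation}\label{eq:m}
m(E)=\frac{E-\sqrt{E^2-4}}2,\qquad \alpha(E)=\frac E{m(E)},\qquad \rho(E)=1-bI(\alpha(E)).
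\end{equation}
The function $\rho$ decreases from $1-b/b_*$ and vanishes at some $E_{\max}>2$. The following holds with probability tending to one (see \cite{ADK1,ADK2}):
\begin{itemize}
\item all but $o(N)$ eigenvalues lie in $[-2,2]$, and $\lambda_N$ is of order $\sqrt d$;
\item a vertex of degree $ad$ with $a>2$ produces an eigenvalue close to $a/\sqrt{a-1}$;
\item for $E\in(2,E_{\max})$, there are $N^{\rho(E)+o(1)}$ eigenvalues above $E$.
\end{itemize}
For $t>2$, consider the point process
\begin{equation}\label{eq:Xi}
\Xi(t)=\sum_{j=1}^N\delta_{\nu(t)(\lambda_j-t)},
\end{equation}
where $\nu$ is the explicit density of states given in \eqref{eq:nu}. Our main result is

\begin{Th}\label{th:main}
Fix $E\in(2,E_{\max})$ and let $J=[E,E+d^{-2}]$.
\begin{enumerate}
\item If $\rho(E)<1/2$, the law of $\Xi(t)$, for fixed $\G$ and $t$ uniform in $J$, converges in probability to that of the Poisson process of intensity $1$.
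\item If $\rho(E)>1/2$, this convergence fails along every subsequence, even after averaging over $\G$.
\end{enumerate}
\end{Th}

\noindent Both cases occur when $b<b_*/2$. When $b\ge b_*/2$, the first case covers all of $(2,E_{\max})$. The threshold $\rho=1/2$ was predicted by Tarzia \cite{Ta}, from Mott's criterion and numerical computations.

Alt, Ducatez and Knowles proved Poisson statistics for the extreme eigenvalues \cite{ADK3}, that is, at $\rho=0$; see \cite{HM} for constant degree. In \cite{ADK4} they proved that the eigenvectors are localized when $\rho<1/24$, together with a polynomial lower bound on the spacings. They expect all eigenvectors to be localized up to $\rho=1/4$. This is consistent with Theorem~\ref{th:main}, since local statistics do not see a small proportion of resonant pairs. In the bulk, GOE statistics are proved in \cite{HK} for $d\gg(\log N)^2$. To our knowledge, the local statistics had not been determined at any energy in $(2,E_{\max})$.

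Part (1) is a form of Minami's asymptotic ergodicity \cite{Mi}. We follow the strategy by which Klopp \cite{Kl}, building on \cite{GK}, proved this property for the Anderson model. There, the eigenvalues are replaced by i.i.d.\ local eigenvalues, and an average over the reference energy allows one to discard the energies where the a priori estimates fail. We use the first idea below the threshold and the second above it. The inputs of \cite{Kl}, namely independence at a distance and the Wegner and Minami estimates, are not available for $\G$ and have to be replaced.

\section{The results}

\subsection{The setting}
Write $m=m(t)$ and $\alpha=\alpha(t)$, so that $m=1/(t-m)\in(0,1)$ and $\alpha=1+m^{-2}$. Let $\pi_k=e^{-d}d^k/k!$, and let $n$ be the centered Gaussian density of variance $\alpha m^6$. Define
\begin{equation}\label{eq:nu}
\nu(t)=\beta Nd\sum_{k\ge0}\pi_k\,n\Big(m(\alpha d-k)-\frac{\alpha m^5}{1-m^2}\Big),\qquad \beta=\frac2{1-m^2}.
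\end{equation}
We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $N$, and $X\asymp Y$ if also $Y\lesssim X$. As $\pi_{k-1}/\pi_k=k/d$, for any fixed $L>\log\alpha$ one has
\begin{equation}\label{eq:sum}
\nu(t)\asymp Nd\,\pi_{\lfloor\alpha d\rfloor}\asymp Nd\sum_k\pi_ke^{-L|k-\alpha d|}.
\end{equation}
Thus $\nu(t)=N^{\rho(t)+o(1)}$, and $\nu(t)/\nu(E)\to1$ when $d|t-E|\to0$. From now on, $E\in(2,E_{\max})$ is fixed and $\rho=\rho(E)$.

\subsection{Below the threshold}
Here no average over the energy is needed.

\begin{Th}\label{th:poisson}
Assume $\rho<1/2$. If $t_N\to E$, then $\Xi(t_N)$ converges in law to the Poisson process of intensity $1$. If also $t'_N\to E$ and $|t_N-t'_N|\ge N^{-\rho/2}$, then $\Xi(t_N)$ and $\Xi(t'_N)$ converge jointly to independent processes.
\end{Th}

\subsection{Above the threshold}
Let $\nu=\nu(E)$. For a pair of consecutive eigenvalues, define
\[
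c_j=\frac{\lambda_j+\lambda_{j+1}}2,\qquad s_j=\nu(\lambda_{j+1}-\lambda_j),\qquad Y_j=\sum_{i\ne j,j+1}\frac1{\nu^2(\lambda_i-c_j)^2}.
\]
A bound on $Y_j$ says that the other eigenvalues do not crowd around the pair.

\begin{Th}\label{th:repulsion}
Assume $\rho>1/2$. For $M\ge1$, there exists $C_M$ such that, for $0<\gamma<1/(80\sqrt M)$,
\[
\limsup_{N\to\infty}\frac1{\nu|J|}\,\esp\,\#\{j;\ c_j\in J,\ \gamma\le s_j\le2\gamma,\ Y_j\le M\}\le C_M\gamma^2.
\]
\end{Th}

\noindent The exponent $2$ is that of the GOE, whereas a Poisson process gives the exponent $1$. The proof uses only that $\nu=N^{\rho+o(1)}$. Lemma~\ref{le:density} shows that $\nu(E)$ is the order of the mean density of eigenvalues in $J$ in this regime too.

\begin{Rem}
Tarzia also predicts that the limit is the GOE process when $\rho>1/2$. We do not identify the limit in that case, and we do not treat $\rho=1/2$.
\end{Rem}

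\subsection{Outline of the paper}
Section~\ref{sec:graph} collects properties of $\G$. In particular, removing the vertices of large degree opens a spectral gap around $E$, as in \cite{ADK4}.

Theorem~\ref{th:poisson} is proved in section~\ref{sec:poisson}. Given the remaining graph, the removed vertices carry i.i.d.\ local eigenvalues, which are coupled by terms of size at most about $N^{-1/2}$. The main step is a local limit theorem for their law down to the scale $N^{-1/2+\delta}$. It rests on a self-improving bound for a characteristic function, a Fourier counterpart of the iterated Kesten inequality of \cite{ADK4}.

Theorem~\ref{th:repulsion} is proved in section~\ref{sec:repulsion}. We transfer to the edges of $\G$ a vector field that rotates pairs of eigenvectors. Repulsion then follows because the variance of its divergence is nonnegative. Section~\ref{sec:main} derives Theorem~\ref{th:main}.

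\section{The graph and its spectrum outside the bulk}\label{sec:graph}
An event is called \emph{overwhelming} if it has probability $1-O(N^{-10})$. We write $S_x$ for the set of neighbors of $x$ and $D_x=|S_x|$. The graph $\G^x$ is obtained from $\G$ by erasing the edges at $x$. For matrices, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. This section only uses $d\sim b\log N$, so it applies to $\G^x$ as well.

\subsection{Degrees and small subgraphs}
We use one known spectral estimate.

\begin{Th}[{\cite[Theorem 2.1 and section 6]{ADK1}}]\label{th:ADK}
With overwhelming probability, $\|H-\esp H\|\lesssim1$ and, as quadratic forms,
\[
H-\esp H\le1+\diag(D_x/d)+o(1).
\]
\end{Th}

\noindent Let $\mathbf e$ be the constant unit vector. As $\esp H=\sqrt d\,\mathbf e\mathbf e^T+o(1)$, it follows that
\begin{equation}\label{eq:small}
H\ge-C,\qquad\text{and}\qquad\|H\car_X\|\lesssim1\ \text{ whenever }|X|\le N/d.
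\end{equation}

\begin{Le}\label{le:graph}
Fix $\eps_0\in(0,1/2)$, and call $x$ atypical if $|D_x-d|>\eps_0d$. Fix $a>2$ and $\rho'>\max(1-bI(a),0)$. There are $c,C_0,K_0>0$ such that, for any fixed $r$, the following holds with overwhelming probability.
\begin{enumerate}
\item All degrees are at most $C_0d$. At most $N^{1-c}$ vertices are atypical, and at most $N^{\rho'}$ have degree at least $ad-1$.
\item A connected subgraph with at most $r$ vertices contains at most $K_0$ atypical vertices, and has at most $K_0$ more edges than vertices.
\item A set of $j\le N/d^{10}$ vertices spans at most $3j/2+K_0$ edges.
\end{enumerate}
\end{Le}

\begin{proof}
Given a bounded set of vertices, the numbers of their neighbors outside this set are independent binomial variables. So (1) follows from Chernoff's bound and Markov's inequality for a high factorial moment. For the same reason, the expected number of subgraphs violating (2) is at most $d^{C_r}(N^{1-cK_0}+N^{-K_0})$. The probability that a set of size $j$ violates (3) is at most
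\[
(eN/j)^j(jd/N)^{3j/2+K_0}\le2^{-j}(jd/N)^{K_0}.
\]
It remains to sum over $j$ and to take $K_0$ large.
\end{proof}

\subsection{A spectral gap}\label{sec:gap}
Let $0<\delta<(1-\rho)/20$. Pick $a\in(2,\alpha(E))$ so close to $\alpha(E)$ that
\[
1-bI(a)<\rho+\delta\qquad\text{and}\qquad\kappa:=\tfrac15\big(E-a/\sqrt{a-1}\big)\le1.
\]
Let $V=\{x;\ D_x\ge ad\}$ and $H^\circ=\car_{V^c}H\car_{V^c}$. We use Lemma~\ref{le:graph} with $\rho'=\rho+\delta$.

\begin{Le}\label{le:gap}
With overwhelming probability, $H^\circ$ has exactly one eigenvalue in $[E-4\kappa,\infty)$, and it is at least $\sqrt d/2$. Moreover, $H$ has at most $N^{\rho+\delta}+1$ eigenvalues in $[E-4\kappa,\infty)$, and
\begin{equation}\label{eq:semi}
\|u\|\lesssim\|\car_Vu\|+\|(H-\lambda)u\|\qquad\text{for }u\in\R^N,\ |\lambda-E|\le3\kappa.
\end{equation}
\end{Le}

\begin{proof}
Let $\tau=1+\eps_0$ and $U=\{x;\ D_x>\tau d\}$. Let $B$ be the $r$-neighborhood of $U$; then $|B|\le N/d$. Let $\chi_1(x)$ and $\chi_2(x)$ be the cosine and the sine of $\frac\pi2\min(\dist(x,U)/r,1)$. For $u$ supported in $V^c$, the IMS formula reads
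\[
\langle u,Hu\rangle=\sum_i\langle\chi_iu,H\chi_iu\rangle+\frac12\sum_{x,y,i}H_{xy}u_xu_y(\chi_i(x)-\chi_i(y))^2.
\]
The last sum involves only $x,y\in B$, so it is $O(r^{-2})\|u\|^2$ by \eqref{eq:small}. As $\chi_2$ vanishes on $U$, Theorem~\ref{th:ADK} bounds the term $i=2$ by $(1+\tau+o(1))\|\chi_2u\|^2+\sqrt d\,\langle\chi_2\mathbf e,u\rangle^2$.

For the term $i=1$, apply Lemma~\ref{le:graph}(2) with a larger $r$. A component of the graph induced on $B$ contains at most $K_0$ points of $U$. Hence it has bounded diameter, and so at most $K_0$ more edges than vertices. Erase boundedly many edges in each component, which changes $H$ by $O(d^{-1/2})$ in norm, to get trees containing at most one point of $U$ each.

Within $B\setminus V$, each tree then has a root of degree at most $ad$, and its other degrees are at most $\tau d$. Schur's test with the weight $((a-\tau)d)^{-\mathrm{depth}/2}$ bounds the norm of $H$ on it by $a/\sqrt{a-\tau}$.

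Taking $\eps_0$ small and $r$ large, we get $H^\circ<E-4\kappa$ on a hyperplane. Also $\langle\mathbf e,H^\circ\mathbf e\rangle\ge\sqrt d-C$. This proves the first claim, and the second follows by interlacing. Finally, \eqref{eq:semi} follows from \eqref{eq:small} and the identity
\[
(H^\circ-\lambda)\car_{V^c}u=\car_{V^c}(H-\lambda)u-\car_{V^c}H\car_Vu.\qedhere
\]
\end{proof}

\subsection{A unique continuation estimate}
The next lemma says that an approximate eigenvector cannot be very small outside a small set. The argument is akin to the spreading arguments used for expander codes \cite{GLR}.

\begin{Le}\label{le:uc}
With overwhelming probability, for every $S\subset[N]$ with $|S|\le N/d^{12}$, there is a set $S^*$ with $|S^*|\lesssim d|S|+N^{1-c}$ such that, for $u\in\R^N$ and $2\le\lambda\le E_{\max}$,
\[
\|u\|\le e^{C\log N/\log d}\big(\|\car_{S^c}u\|+\|\car_{S^*}(H-\lambda)u\|\big).
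\]
\end{Le}

\begin{proof}
Let $\mathcal L=\{x;\ D_x<d/2\}$, and let $S^*$ consist of $\mathcal L$ and the neighbors of $S$. For $X\subset S\setminus\mathcal L$, set
\[
\mathcal N(X)=\|\car_{(X\cup\mathcal L)^c}u\|+\|\car_{S^*}(H-\lambda)u\|.
\]
Let $X^+$ consist of $X$ and the vertices of $\mathcal L$ joined to $X$ by a path through $\mathcal L$. By Lemma~\ref{le:graph}(2), $|X^+|\lesssim|X|$ and $\|\car_{\mathcal L}H\car_{\mathcal L}\|\lesssim d^{-1/2}$. No vertex of $\mathcal L\setminus X^+$ has a neighbor in $X^+$. Evaluating $(H-\lambda)u$ on $\mathcal L\setminus X^+$ and using \eqref{eq:small}, we get
\begin{equation}\label{eq:out}
\|\car_{(X^+)^c}u\|\lesssim\mathcal N(X).
\end{equation}

Call $y\notin X^+$ a private neighbor of $x\in X$ if $x$ is its only neighbor in $X^+$. Let $X'$ be the set of $x\in X$ with fewer than $d/4$ private neighbors. If $y$ is a private neighbor of $x$, then
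\[
u_x/\sqrt d=((H-\lambda)u)_y-((H-\lambda)\car_{(X^+)^c}u)_y.
\]
Square this and sum over $y$. By \eqref{eq:small} and \eqref{eq:out}, $\|\car_{X\setminus X'}u\|\lesssim\mathcal N(X)$. Thus $\mathcal N(X')\lesssim\mathcal N(X)$.

Let $Z$ be the set of vertices outside $X^+$ with at least two neighbors in $X^+$. Let $e_1$ count the edges inside $X^+$, and $e_2$ the edges from $X^+$ to $Z$. As $|Z|\le e_2/2$, Lemma~\ref{le:graph}(3) gives $e_1+e_2/4\le\frac32|X^+|+K_0$. Each vertex of $X'$ contributes at least $d/4$ to $2e_1+e_2$, so $|X'|\lesssim|X|/d$.

Starting from $X=S\setminus\mathcal L$, we thus reach the empty set in $O(\log N/\log d)$ steps. We conclude by \eqref{eq:out} for $X=\emptyset$.
\end{proof}

\section{The proof of Theorem~\ref{th:poisson}}\label{sec:poisson}
In this section $t=t_N\to E$, and $m,\alpha,\beta,\nu$ are evaluated at $t$.

\subsection{Distribution of the local eigenvalues}\label{sec:local}
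Fix a smooth bounded real function $f_0$ with $f_0(s)=1/s$ for $|s|\ge\kappa$. For any graph on $[N]$, set
\[
R=f_0(t-H^\circ),\qquad g_y=R_{yy}.
\]
One always has $\|R\|\lesssim1$, and $R=(t-H^\circ)^{-1}$ on the event of Lemma~\ref{le:gap}.

With probability $1-o(1)$, a ball of fixed radius around the vertex $1$ is a tree whose degrees are all $d(1+o(1))$. By the method of moments, the spectral measure of $H^\circ$ at this vertex converges in probability to the semicircle law. Hence
\begin{equation}\label{eq:weak}
\esp|g_1-m|^2\to0,\qquad\esp\Big|(R^2)_{11}-\frac{m^2}{1-m^2}\Big|\to0.
\end{equation}
Given the graph, let $y_1,y_2,\dots$ be i.i.d.\ uniform in $[N]$, with law $P$. Set $X_k=g_{y_1}+\dots+g_{y_k}$ and $T=N^{1/2-\delta}$. The following lemma holds for every $\rho\in(0,1)$.

\begin{Le}\label{le:llt}
With overwhelming probability, the following holds for both $\G$ and $\G^1$. For any fixed $L$, any $d\le k\le C_0d$ and any interval $I$ with $1/T\le|I|\le1$,
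\begin{equation}\label{eq:wegner}
P(X_k\in I)\le C_L|I|e^{-L\dist(I,km)}.
\end{equation}
If $|k-\alpha d|\le L$, $N^\delta/T\le|I|\le1/d$ and $\xi\in I$, then, uniformly,
\begin{equation}\label{eq:llt}
P(X_k\in I)=|I|\Big[n\Big(\xi-km-\frac{\alpha m^5}{1-m^2}\Big)+o(1)\Big].
\end{equation}
\end{Le}

\noindent Its proof is postponed to section~\ref{sec:llt}.

\subsection{Reduction to i.i.d.\ local eigenvalues}
Assume $\rho<1/2$ and take $\delta<(1-2\rho)/20$. We condition on $V$, on the graph induced on $V$, and on $H^\circ$. With probability $1-o(1)$:
\begin{itemize}
\item $H^\circ$ satisfies the conclusions of Lemmas~\ref{le:gap} and~\ref{le:llt}, and its graph has at most $N^{\rho+\delta}$ vertices of degree at least $ad-1$;
\item $V$ spans no edge, as the expected number of such edges is $O(N^{2\rho+2\delta-1})$;
\item $|V|=(1+o(1))N\sum_{k\ge ad}\pi_k$, by the second moment method;
\item $N^{-1}\sum_y|(R^2)_{yy}-m^2/(1-m^2)|=o(1)$, by \eqref{eq:weak}.
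\end{itemize}
We fix such data. Let $\mathbb Q$ be the law under which the $(S_x)_{x\in V}$ are i.i.d.\ Bernoulli($p$) subsets of $V^c$ conditioned on $ad\le|S_x|\le C_0d$. For $k$ in this range, the Poisson approximation gives
\begin{equation}\label{eq:size}
|V|\,\mathbb Q(|S_x|=k)=(1+o(1))N\pi_k.
\end{equation}
Up to an event of probability $o(1)$, the true law of $(S_x)_{x\in V}$ is $\mathbb Q$ conditioned on all vertices of $V^c$ having degree less than $ad$. This condition holds if the $S_x$ are disjoint and avoid the vertices of degree at least $ad-1$ in the graph of $H^\circ$. That event has $\mathbb Q$-probability $1-O(d^2N^{2\rho+2\delta-1})$. So we may work under $\mathbb Q$.

Given $|S_x|=k$, the set $S_x$ is distributed as $\{y_1,\dots,y_k\}$ conditioned on an event of probability $1-O(dN^{\rho+\delta-1})$. Replacing $S_x$ by the i.i.d.\ sample thus changes probabilities by $o(1/|V|)$. In upper bounds for nonnegative quantities, it costs a factor at most $2$.

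For $x\in V$, define
\begin{equation}\label{eq:Delta}
\Delta_x=t-\frac1d\sum_{y\in S_x}g_y,\qquad\xi_x=-\frac\nu\beta\Delta_x.
\end{equation}
The $\xi_x$ are the rescaled local eigenvalues, and they are i.i.d. Let $I$ be a fixed bounded interval. As $dt=m\alpha d$, estimates \eqref{eq:size}, \eqref{eq:llt}, \eqref{eq:wegner} and \eqref{eq:sum} give
\[
|V|\,\mathbb Q(\xi_x\in I)=(1+o(1))\sum_{ad\le k\le C_0d}N\pi_k\,P\Big(X_k\in dt+\frac{d\beta}\nu I\Big)+o(1)\longrightarrow|I|.
\]
Hence $\sum_{x\in V}\delta_{\xi_x}$ converges to the Poisson process of intensity $1$.

Near $E$, each $g_y$ decreases with $t$, so $\Delta_x$ increases with slope at least $1$. If $|t-t'|\ge N^{-\rho/2}$, no vertex can therefore contribute to bounded intervals at both energies. The joint counts are multinomial, and the two limits are independent.

It remains to compare the $\xi_x$ with the eigenvalues. Let $h=\car_{V^c}H\car_V$. For $|\lambda-E|\le\kappa$, consider the following matrices on $\R^V$:
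\[
\mathcal M(\lambda)=\lambda-h^T(\lambda-H^\circ)^{-1}h,\qquad\Delta=\diag(\Delta_x),\qquad K=|\Delta|+\nu^{-1}.
\]

\begin{Le}\label{le:schur}
For any fixed $s\in\R$, in probability,
\[
\big\|K^{-1/2}\big(\mathcal M(t+s/\nu)-\Delta-\beta s/\nu\big)K^{-1/2}\big\|\to0.
\]
\end{Le}

\noindent The matrix $\mathcal M(\lambda)$ is a Schur complement of $\lambda-H$. By Sylvester's law of inertia and Lemma~\ref{le:gap}, the number of eigenvalues of $H$ above $\lambda$ is one plus the number of negative eigenvalues of $\mathcal M(\lambda)$.

Suppose the norm in Lemma~\ref{le:schur} is at most a small $\eps$. Then $\nu\mathcal M(t+s/\nu)$ lies between the diagonal matrices with entries $\beta(s-\xi_x)\pm\eps(\beta|\xi_x|+1)$. Its number of negative eigenvalues thus lies between the numbers $\#\{x;\ \xi_x>s\pm C_s\eps\}$. These coincide with probability $1-O(\eps)-o(1)$.

So, for any fixed $s<s'$, with probability $1-o(1)$, the process $\Xi(t)$ has exactly $\#\{x;\ \xi_x\in(s,s']\}$ points in $(s,s']$. Theorem~\ref{th:poisson} follows, once Lemmas~\ref{le:llt} and~\ref{le:schur} are proved.

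\subsection{The proof of Lemma~\ref{le:schur}}
When the $S_x$ are disjoint, $\|h\|\lesssim1$ and
\[
\mathcal M(t+s/\nu)=\Delta-W+\frac s\nu\big(\diag(\beta_x)+W'\big)+O(\nu^{-2}),
\]
where
\[
W_{xx'}=\frac1d\sum_{\substack{y\in S_x,\ y'\in S_{x'}\\(x,y)\ne(x',y')}}R_{yy'},\qquad\beta_x=1+\frac1d\sum_{y\in S_x}(R^2)_{yy},
\]
and $W'$ is defined like $W$ with $R^2$ in place of $R$. The remainder is negligible since $K\ge\nu^{-1}$.

For independent uniform $y,y'$, the mean of $R_{yy'}^2$ is $\|R\|_2^2/N^2\lesssim1/N$. Given one or two of the sampled neighbors of $x$, apply \eqref{eq:wegner} to the others. It shows that $|\Delta_x|\le r$ has probability $O(dr)$ for all $r\ge1/\nu$. So the conditional means of $K_{xx}^{-1}$ and $K_{xx}^{-2}$ are $O(d\log N)$ and $O(d\nu)$. Applying the Cauchy--Schwarz inequality to the sum defining $W_{xx'}$, we obtain
\[
\esp_{\mathbb Q}\|K^{-1/2}WK^{-1/2}\|_2^2\le d^C\,\frac{|V|^2+|V|\nu}N\longrightarrow0,
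\]
because $\rho+\delta<1/2$. The same bound holds for $W'$.

The diagonal term contributes $|s|\max_x|\beta_x-\beta|/(\beta|\xi_x|+1)$. The vertices with $|\xi_x|>L$ give $O(1/L)$. For the others, note that $\beta=1+\alpha m^2/(1-m^2)$, so
\[
|\beta_x-\beta|\lesssim\frac{\big||S_x|-\alpha d\big|}d+\frac1d\sum_{y\in S_x}\Big|(R^2)_{yy}-\frac{m^2}{1-m^2}\Big|.
\]
Condition on $|S_x|$ and on one sampled neighbor. Then \eqref{eq:wegner}, \eqref{eq:size} and \eqref{eq:sum} give $\esp_{\mathbb Q}\sum_x|\beta_x-\beta|\car_{|\xi_x|\le L}\to0$. Letting $L\to\infty$ proves the lemma.\qed

\subsection{The proof of Lemma~\ref{le:llt}}\label{sec:llt}
Set
\[
\psi(s)=\frac1N\sum_ye^{isg_y},\qquad\phi(s)=\esp\,\psi(s)=\esp\,e^{isg_1},\qquad\mu=\esp\,g_1.
\]
The characteristic function of $X_k$ is $\psi^k$.

\subsubsection{Concentration}
In any graph, adding or erasing one edge changes at most two rows and two columns of $H^\circ$, and each of these has norm at most $\sqrt a$. As $f_0'$ has an integrable Fourier transform, Duhamel's formula gives $\|f_0(X)-f_0(X')\|_1\lesssim\|X-X'\|_1$ for symmetric $X,X'$. So one edge changes $g$ by $O(1)$ in $\ell^1$, and $\psi(s)$ by $O(|s|/N)$.

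For $|s|\le T$, the edge exposure martingale of $\psi(s)$ therefore has increments $O(T/N)$ and predictable quadratic variation $O(dT^2/N)=O(dN^{-2\delta})$. By Freedman's inequality \cite{Fr} and a net in $s$, with overwhelming probability,
\begin{equation}\label{eq:conc}
\sup_{|s|\le T}|\psi(s)-\phi(s)|+\sum_{i=1,2}\Big|\frac1N\sum_yg_y^i-\esp\,g_1^i\Big|\le N^{-\delta/2}.
\end{equation}
As $\G^1$ differs from $\G$ by $O(d)$ edges, \eqref{eq:conc} holds for $\G^1$ as well, with the same $\phi$ and $\esp\,g_1^i$.

\subsubsection{The first two moments}
Mark with a prime the objects associated with $\G^1$; they are independent of $S_1$. Let $F(y)=1/(t-y)$ and
\[
Y=\frac1d\sum_{y\in S_1}g'_y,\qquad Z=\frac1d\sum_{y\ne y'\in S_1}R'_{yy'}.
\]
With probability $1-O(N^{-c})$, the sets $V$ and $V'$ coincide and do not meet $S_1\cup\{1\}$. Schur's formula then gives
\begin{equation}\label{eq:cavity}
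g_1=F(Y+Z).
\end{equation}
Moreover, $\esp|Z|\le(p^2/d)N\,\esp\|R'\|_2\lesssim dN^{-1/2}$. On the event \eqref{eq:conc} for $\G^1$,
\[
Y-\mu=m\frac{D_1-d}d+Y'+O(N^{-\delta/2}),\qquad Y'=\frac1d\sum_{y\ne1}(A_{1y}-p)(g'_y-m).
\]
Here $\esp|Y'|^2\le(\esp|g_1-m|^2+O(N^{-c}))/d$. By \eqref{eq:weak} and the boundedness of $g'$, we get
\[
\esp(Y-\mu)=O(N^{-c}),\qquad\esp(Y-\mu)^2=\frac{m^2+o(1)}d,\qquad\esp(Y-\mu)^4\lesssim d^{-2}.
\]
Expand \eqref{eq:cavity} around $\mu=m+o(1)$. Since $g_1$ is bounded, the remainder estimate also holds when $Y+Z$ is not close to $\mu$. One has $F(m)=m$, $F'(m)=m^2$ and $F''(m)=2m^3$. We find $\mu=F(\mu)+(m^5+o(1))/d$ and $\esp|g_1-\mu|^4\lesssim d^{-2}$. Thus $\esp|g_1-m|^2\lesssim1/d$, so $\esp|Y'|^2\lesssim d^{-2}$. This yields
\begin{equation}\label{eq:moments}
\mu=m+\frac{m^5+o(1)}{(1-m^2)d},\qquad\esp\Big|g_1-\mu-m^3\frac{D_1-d}d\Big|^2\lesssim d^{-2}.
\end{equation}

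\subsubsection{A self-improving inequality}
Let $\phi_*(s)=(|\phi(s)|+N^{-\delta/2})^{d/2}$. We claim that there are $c>0$ and a sequence $\eps_N\to0$, with $\eps_N\ge1/d$, such that
\begin{equation}\label{eq:improve}
|\phi(s)|\le\eps_N+Cs\sup_{cs/d\le s'\le s/d}\phi_*(s')\qquad\text{for }d\le s\le T.
\end{equation}
Let $\chi$ be a smooth cutoff, equal to $1$ near $m$, on whose support $2c\le F'\le1-c$. As $T\,\esp|Z|\to0$, \eqref{eq:cavity} gives, uniformly in $s$,
\[
\phi(s)=\esp\big[\chi(Y)e^{isF(Y)}\car_{d/2\le D_1\le2d}\big]+o(1).
\]
At the cost of another $o(1)$, we assume \eqref{eq:conc} for $\G^1$ and replace $S_1$ by $D_1$ i.i.d.\ uniform vertices. The conditional characteristic function of $Y$ at $\sigma$ is then bounded by $\phi_*(\sigma/d)$ for $|\sigma|\le dT$.

Write $\chi(y)e^{isF(y)}=\int q(\sigma)e^{i\sigma y}d\sigma$. Then $|q|\lesssim1$, and two integrations by parts give $|q(\sigma)|\lesssim(|\sigma|+s)^{-2}$ for $\sigma\notin[cs,s]$. This proves \eqref{eq:improve}.

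\subsubsection{The iteration}
We use Cram\'er's inequality: if $|\phi|\le1/2$ on $[s_1,2s_1]$, then $|\phi(s)|\le1-s^2/(8s_1^2)$ on $[0,s_1]$. It follows from $1-|\phi(js)|\le j^2(1-|\phi(s)|)$ for integers $j$.

By \eqref{eq:moments}, $|\phi(s)|\le e^{-cs^2/d}+Cs/d$ for $s\le d^{0.9}$. So $|\phi|\le1/2$ on $[C\sqrt d,d^{0.9}]$, and Cram\'er's inequality gives
\begin{equation}\label{eq:low}
\phi_*(s)\lesssim e^{-c\min(s^2,d^{0.2})}
\end{equation}
for $0\le s\le d^{0.9}$. By \eqref{eq:improve}, $|\phi|\le2\eps_N$ on $[d^{1.2},d^{1.9}]$. Cram\'er's inequality now gives $|\phi|\le1-d^{-0.6}/8$ on $[d^{0.9},d^{1.2}]$. Hence \eqref{eq:low} holds for all $0\le s\le d^{1.9}$. By \eqref{eq:improve} again, $|\phi|\le2\eps_N$ on $[d^{1.2},d^{2.9}]$.

Suppose that $|\phi|\le2\eps_N$ on $[d^{1.2},s_1]$ for some $s_1\ge d^{2.9}$. On this interval $\phi_*\le(3\eps_N)^{d/2}\le N^{-10}$. So \eqref{eq:improve} extends the bound to $[d^{1.2},\min(ds_1,T)]$. By induction,
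\begin{equation}\label{eq:high}
\phi_*(s)\le N^{-10}\qquad\text{for }d^{1.2}\le s\le T.
\end{equation}

\subsubsection{Fourier inversion}
Assume \eqref{eq:conc}. By \eqref{eq:low} and \eqref{eq:high}, $\int_{-T}^T|\psi|^k\lesssim1$ for $k\ge d/3$. If $|k-\alpha d|\le L$, then \eqref{eq:moments}, the fourth moment bound and dominated convergence give
\[
\int_{-T}^T\big|\psi(s)^k-e^{ik\mu s-\alpha m^6s^2/2}\big|\,ds\to0.
\]
For any interval $I$, there are integrable functions $\chi_-\le\car_I\le\chi_+$ with Fourier transforms supported in $[-T,T]$ and $\int|\chi_\pm-\car_I|=2\pi/T$. These are Selberg's functions; see \cite{Va}. Fourier inversion applied to $\chi_\pm(X_k)$ gives \eqref{eq:llt}. It also gives $P(X_k\in I)\lesssim|I|$ for $k\ge d/3$ and $|I|\ge1/T$.

Finally, $g_{y_1}-m$ is bounded, and its first two moments are $O(1/d)$. So the mean of $e^{L|X_k-km|}$ is at most $C_L$ for $k\le C_0d$. Split $X_k-km$ into two independent halves. If $X_k\in I$, one half is at least $\dist(I,km)/2$ in modulus. Conditioning on that half and using the bound $O(|I|)$ for the other, we obtain \eqref{eq:wegner}.\qed

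\section{The proof of Theorem~\ref{th:repulsion}}\label{sec:repulsion}
Assume $\rho>1/2$. Fix $0<\eps<10^{-3}\min(2\rho-1,1-\rho)$, and use section~\ref{sec:gap} with $\delta=\eps/2$. Let $\Omega$ be the overwhelming event on which the conclusions of section~\ref{sec:graph} hold. Set
\[
\ell=N^{20\eps},\qquad w=\ell/\nu,\qquad\theta=N^{2\eps}\nu/N.
\]
The assumption $1/2<\rho<1$ gives
\begin{equation}\label{eq:scales}
\ell^{10}N=o(\nu^2),\qquad\ell^{10}\theta=o(1),\qquad w=o(N^{-1/2}),\qquad N^{-1/2}=o(\theta).
\end{equation}
We work in a window of width of order $w$ around $t\in J$, and we write $\esp_t$ for the average over $t\in J$. Implicit constants may depend on $\gamma$ and $M$, but $C_M$ does not depend on $\gamma$. We fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{A vector field that rotates pairs of eigenvectors}
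Let $s_0=1/(10\sqrt M)$. Choose a smooth function $f$, with values in $[0,1]$ and support in $[\gamma/2,s_0]$, such that
\begin{itemize}
\item $f$ is nondecreasing on $[0,s_0/2]$, and $(f^2)'\ge1/(4\gamma)$ on $[\gamma,2\gamma]$;
\item $|f'|\le C_M$ on $[s_0/2,s_0]$.
\end{itemize}
Let $\mathrm{Sym}$ be the Euclidean space of real symmetric $N\times N$ matrices. For $H\in\mathrm{Sym}$ with orthonormal eigenvectors $(u_j)_j$, define
\[
\zeta_j=\zeta(Y_j/M)\,\zeta(4|c_j-t|/w),\qquad F_j=f(s_j)\zeta_j,
\]
\[
\Theta(H)=\sum_jF_j\,(u_ju_{j+1}^T+u_{j+1}u_j^T)\otimes(u_j\wedge u_{j+1})\in\mathrm{Sym}\otimes\Lambda^2\R^N.
\]
The vectors $u_i\wedge u_j$, $i<j$, are taken to be orthonormal. The last factor makes $\Theta$ independent of the signs of the eigenvectors.

If $F_j\ne0$, all other eigenvalues are at distance at least $7s_0/\nu$ from $c_j$. So the pairs with $F_j\ne0$ are disjoint, there are at most $C_M\ell$ of them, and $\Theta$ is smooth. We regard $\Theta$ as a matrix with entries in $\Lambda^2\R^N$. By orthogonality, for any real matrix $X$,
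\begin{equation}\label{eq:Theta}
\|\Theta\|_2\lesssim\sqrt\ell,\qquad\|X\Theta\|_2\le\|X\|_2.
\end{equation}

A linear map $\mathcal K:\mathrm{Sym}\to\mathrm{Sym}\otimes\Lambda^2\R^N$ has components $\mathcal K_\sigma:\mathrm{Sym}\to\mathrm{Sym}$, where $\sigma$ runs over an orthonormal basis of $\Lambda^2\R^N$. Set
\[
[\mathcal K,\mathcal K']=\sum_\sigma\tr(\mathcal K_\sigma\mathcal K'_\sigma).
\]
This does not depend on the basis, and $|[\mathcal K,\mathcal K']|\le\|\mathcal K\|_2\|\mathcal K'\|_2$.

Let $L$ be the differential of $\Theta$ at $H$, and let $G(z)=(z-H)^{-1}$. Let $P$ be the spectral projector of $H$ on $[t-w,t+w]$, and set $\mathcal JX=PXP$.

\begin{Le}\label{le:trace}
One has $\|L\|_2^2\lesssim\ell\nu^2$, $\|L(1-\mathcal J)\|_2^2\lesssim\ell\,\|G(t+iw)\|_2^2$ and
\[
[L,L]\le\nu^2\Big(C_M\ell-4\sum_j\zeta_j^2\,\frac{(f^2)'(s_j)}{s_j}\Big).
\]
\end{Le}

\begin{proof}
We write matrices in the basis $(u_i)_i$. In the direction $X$, a simple eigenvalue $\lambda_j$ has derivative $X_{jj}$, and $u_j$ has derivative $\sum_{i\ne j}u_iX_{ij}/(\lambda_j-\lambda_i)$.

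Let $F=F_j\ne0$ and $l=j+1$, and let $\partial_i=\partial/\partial\lambda_i$. For $\sigma=u_j\wedge u_l$, the nonzero entries of $L_\sigma X$ are, up to symmetry,
\begin{gather*}
(L_\sigma X)_{jl}=\sum_i\partial_iF\,X_{ii},\qquad(L_\sigma X)_{jj}=-(L_\sigma X)_{ll}=\frac{2FX_{jl}}{\lambda_l-\lambda_j},\\
(L_\sigma X)_{il}=\frac{FX_{ij}}{\lambda_j-\lambda_i},\qquad(L_\sigma X)_{ij}=\frac{FX_{il}}{\lambda_l-\lambda_i}\qquad(i\ne j,l).
\end{gather*}
The factor $\zeta_j$ depends on $(\lambda_j,\lambda_l)$ only through $c_j$. So $(\partial_l-\partial_j)F=2\nu\zeta_jf'(s_j)$, and
\[
\tr L_\sigma^2=-4\nu^2\zeta_j^2\,\frac{(f^2)'(s_j)}{s_j}+2F^2\sum_{i\ne j,l}\frac1{(\lambda_j-\lambda_i)(\lambda_l-\lambda_i)}.
\]
The last term is at most $4\nu^2Y_j\le8M\nu^2$.

The other components come from differentiating the wedge products. Each is a sum of at most two terms of the form $\pm F(u_ju_l^T+u_lu_j^T)X_{ij}/(\lambda_j-\lambda_i)$, where $\{j,l\}$ is one of the pairs and $i\ne j,l$. As the pairs are disjoint, such a component vanishes on its own range, and its square is zero. This proves the bound on $[L,L]$.

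The two norm bounds follow from the same formulas. Indeed, for $i\ne j,l$ one has $|\partial_iF|\lesssim|\lambda_i-c_j|^{-1}$, and $\sum_{i\ne j,l}(\lambda_i-c_j)^{-2}\le2M\nu^2$. In $L(1-\mathcal J)$, only the terms with $|\lambda_i-t|>w$ appear, and for these $|\lambda_i-c_j|\gtrsim|t+iw-\lambda_i|$.
\end{proof}

\subsection{Reduction to a positivity estimate}
Theorem~\ref{th:repulsion} is a consequence of

\begin{Le}\label{le:positive}
There is a function $\zeta_*=\zeta_*(t,H)\in[0,1]$ such that $\esp\,\esp_t(1-\zeta_*^2)\to0$ and
\[
\esp\,\esp_t\big(\zeta_*^2\,[L,L]\big)\ge-o(\ell\nu^2).
\]
\end{Le}

\noindent Indeed, $(f^2)'(s)/s$ is at least $1/(8\gamma^2)$ on $[\gamma,2\gamma]$, and at least $-C_M$ everywhere. There are at most $C_M\ell$ pairs in the sum. So Lemmas~\ref{le:trace} and~\ref{le:positive} give
\[
\esp\,\esp_t\,\#\{j;\ |c_j-t|\le w/4,\ \gamma\le s_j\le2\gamma,\ Y_j\le M\}\le(C_M\gamma^2+o(1))\ell.
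\]
A pair with $c_j\in J$ is counted for a proportion at least $w/(4|J|)$ of the values of $t$. As $\ell=w\nu$, this proves Theorem~\ref{th:repulsion}.

The rest of this section proves Lemma~\ref{le:positive}. We will represent $\Theta$ by means of edges that move the eigenvalues near $t$ by much less than $1/\nu$.

\subsection{Light vertices}
In this subsection, $H$ is any element of $\mathrm{Sym}$. Define
\begin{equation}\label{eq:omega}
\omega(x)=\int_w^\theta\|G(t+i\eta)\delta_x\|^2d\eta\asymp\sum_j\frac{\theta\,u_j(x)^2}{(|\lambda_j-t|+w)(|\lambda_j-t|+\theta)}.
\end{equation}
Let $r=\re G(t+i\theta)$. For the rest of section~\ref{sec:repulsion}, $g$ denotes the diagonal of $r$. Call $x$ \emph{light} if $\omega(x)\le C\theta$, where $C$ is any fixed constant.

For light $x,y$ and $w\le\eta\le\theta$, \eqref{eq:omega} gives
\begin{equation}\label{eq:light}
\|G(t+i\eta)\delta_x\|^2\lesssim\theta/\eta,\qquad|G_{xy}(t+i\eta)|\lesssim1.
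\end{equation}
For the second bound, split $\sum_ju_j(x)^2/(|\lambda_j-t|+w)$ at $|\lambda_j-t|=\theta$. The near part is $O(\omega(x))$, and by the Cauchy--Schwarz inequality the far part is $O(\sqrt{\omega(x)/\theta})$.

Set $C_1=2/\kappa^2$ and
\[
\chi_x=\zeta\Big(\frac{\omega(x)}{C_1\theta}\Big),\qquad\zeta_*=\zeta\Big(N^{\eps-1}\sum_x(1-\chi_x)\Big),\qquad\Phi=\zeta\Big(\frac{|H-t|}w\Big).
\]
We view $\chi$ as a diagonal matrix. With a small constant $c_*>0$ to be chosen in Lemma~\ref{le:dual}, define
\begin{gather*}
v=\frac{\chi g}{\max(\langle g,\chi g\rangle,c_*N)^{1/2}},\qquad\mathcal P=\chi-vv^T,\qquad\mathcal C=\Phi\mathcal P\Phi+1-\Phi^2,\\
Q=\mathcal P\Phi\max(\mathcal C,N^{-\eps})^{-1},\qquad\Psi=\zeta_*\,Q\Theta Q^T.
\end{gather*}
The field $\Psi$ is supported on the vertices where $\chi\ne0$. We will see that, on $\Omega$, it agrees with $\zeta_*\Theta$ on the range of $P$ and annihilates $g$.

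One has $0\le\mathcal P\le1$ and $\|Q\|\le N^\eps$. For light $x$, \eqref{eq:light} gives $\|\Phi\delta_x\|^2\lesssim w\theta$ and $|v_x|\lesssim N^{-1/2}$. Hence $\|Q^T\delta_x\|^2\lesssim N^{4\eps}\ell/N$ for all $x$, and by \eqref{eq:Theta},
\begin{equation}\label{eq:sup}
\|\Psi_{xy}\|\le\ell^2/N,\qquad\|\Psi\delta_x\|\le\ell^2/\sqrt N.
\end{equation}

Adding the edge $xy$ amounts to adding $B_{xy}=(\delta_x\delta_y^T+\delta_y\delta_x^T)/\sqrt d$ to $H$. For light $x,y$, define
\[
\tau_{xy}=\frac{d-g_xg_y}{\sqrt d},\qquad\tilde B_{xy}=\frac1{\tau_{xy}}\Big(\delta_x\delta_y^T+\delta_y\delta_x^T+\frac{g_y\delta_x\delta_x^T+g_x\delta_y\delta_y^T}{\sqrt d}\Big).
\]

\begin{Le}\label{le:edge}
Let $x,y$ be light, possibly equal.
\begin{enumerate}
\item If $x'$ is light, replacing $H$ by $H\pm B_{xy}$ changes $\omega(x')$ by $o(\theta)$.
\item Mark with a prime the objects associated with $H'=H+B_{xy}$. Then
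\[
\|g'-g\|_{\ell^1}\lesssim1,\qquad\|\chi'-\chi\|_2^2\lesssim\theta/w,\qquad|\zeta_*'-\zeta_*|\lesssim\theta/\sqrt\ell.
\]
\item One has $\Psi'-\Psi=\zeta_*Q(L\tilde B_{xy})Q^T+\mathcal E_{xy}$, where
\[
\|\mathcal E_{xy}\|_2\lesssim N^{3\eps}\theta\,(1+\ell^3|r_{xy}|).
\]
\end{enumerate}
\end{Le}

\begin{proof}
Let $U$ be the $N\times2$ matrix $(\delta_x,\delta_y)$. The resolvent of $H\pm B_{xy}$ is
\begin{equation}\label{eq:krein}
G+GU\,\mathsf T\,U^TG,\qquad\mathsf T=\Big(\pm\sqrt d\begin{pmatrix}0&1\\1&0\end{pmatrix}-U^TGU\Big)^{-1}.
\end{equation}
At $z=t+i\eta$ with $w\le\eta\le\theta$, \eqref{eq:light} gives $\|\mathsf T\|\lesssim d^{-1/2}$. So $G\delta_{x'}$ changes by $O(d^{-1/2})\|GU\|$. This proves (1).

In the same way, $\|(G'-G)(t+i\eta)\|_1\lesssim\theta/\eta$. Taking $\eta=\theta$ gives the bound on $g'-g$. As $\chi_{x'}$ is an $O(\theta^{-1/2})$-Lipschitz function of $\sqrt{\omega(x')}$,
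\[
\|\chi'-\chi\|_2^2\lesssim\frac1\theta\int_w^\theta\|(G'-G)(t+i\eta)\|_2^2\,d\eta\lesssim\frac\theta w.
\]
Hence the argument of $\zeta$ in $\zeta_*$ changes by $O(N^\eps\sqrt{\theta/(Nw)})=O(\theta/\sqrt\ell)$. This proves (2).

We turn to (3), and first estimate $Q'-Q$. The scalar function defining $\Phi$ is an $O(1)$-Lipschitz function of $w/(t+iw-\lambda)$. Taking matrix elements between eigenvectors of $H$ and of $H'$, we get
\[
\|\Phi'-\Phi\|_2\lesssim w\|(G'-G)(t+iw)\|_2\lesssim\theta.
\]
By (1), a vertex where $\chi$ or $\chi'$ is nonzero is light for both $H$ and $H'$. Therefore
\[
\|(\chi'-\chi)\Phi\|_2^2\lesssim w\theta\cdot\theta/w=\theta^2,\qquad\|v'-v\|\lesssim N^{-1/2}\big(\sqrt{\theta/w}+1\big)\lesssim\theta.
\]
Thus $\mathcal P\Phi$ and $\mathcal C$ change by $O(\theta)$ in Hilbert--Schmidt norm, and $\|Q'-Q\|_2\lesssim N^{2\eps}\theta$. With (2) and \eqref{eq:Theta} for $\Theta'$, this gives
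\begin{equation}\label{eq:slow}
\|\Psi'-\Psi-\zeta_*Q(\Theta'-\Theta)Q^T\|_2\lesssim N^{3\eps}\theta.
\end{equation}

It remains to linearize $\Theta'-\Theta$. Consider a pair of eigenvalues of $H$ with $\gamma/3\le s_j\le2s_0$, $Y_j\le3M$ and $|c_j-t|\le2w/3$. There are $O(\ell)$ such pairs. Draw the circles of radius $\gamma/(10\nu)$ around $\lambda_j$ and $\lambda_{j+1}$, and the circle of radius $3s_0/\nu$ around $c_j$. For $z$ on these circles, $|z-\lambda_i|\gtrsim(|\lambda_i-t|+w)/\ell$ for all $i$. So \eqref{eq:omega} gives
\[
\|G(z)U\|^2\lesssim\ell\nu\theta,\qquad U^TG(z)U=U^TrU+O(\ell\theta).
\]
If $U^TGU$ is replaced by $\diag(g_x,g_y)$ in \eqref{eq:krein}, then $U\mathsf TU^T$ becomes $\tilde B_{xy}$. Hence, on the circles,
\[
\|G\tilde B_{xy}G\|_1\lesssim\ell\nu\theta,\qquad\|G'-G-G\tilde B_{xy}G\|_1\lesssim\ell\nu\theta\,(\ell\theta+|r_{xy}|).
\]

The projectors $u_ju_j^T$ and $u_{j+1}u_{j+1}^T$, and the two eigenvalues, are given by Riesz integrals over the small circles. On the large circle, $\nu^2Y_j=-\frac1{2\pi i}\oint(z-c_j)^{-2}\tr G(z)\,dz$. So the two projectors and the numbers $\nu\lambda_j$, $\nu\lambda_{j+1}$, $Y_j$ change by $O(\ell\theta)$. Their changes equal their derivatives in the direction $\tilde B_{xy}$, up to $O(\ell\theta(\ell\theta+|r_{xy}|))$.

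The $j$-th term of $\Theta$ is a function of these quantities with bounded first and second derivatives; it is bilinear in the projectors. Exchanging $H$ and $H'$ shows that every pair contributing to $\Theta'$ arises from one of the pairs considered. Summing over the pairs, we get
\[
\|\Theta'-\Theta-L\tilde B_{xy}\|_2\lesssim\ell^3\theta\,(\theta+|r_{xy}|).
\]
Together with \eqref{eq:slow} and \eqref{eq:scales}, this proves (3).
\end{proof}

\subsection{Discarding the bad energies}
We return to the matrix $H$ of $\G$. On $\Omega$, let $\mathcal O$ be the set of $j$ with $\lambda_j\ge E-4\kappa$, so that $|\mathcal O|\le N^{\rho+\eps/2}+1$.

The indices outside $\mathcal O$ contribute at most $\theta/\kappa^2=C_1\theta/2$ to $\omega(x)$. So $\chi_x<1$ forces $\mathcal O$ to contribute at least $\theta$. Integrating in $t$, we obtain, on $\Omega$,
\begin{equation}\label{eq:bad}
\esp_t\sum_x(1-\chi_x)\lesssim\frac{|\mathcal O|\log N}{\theta|J|}=o(N^{1-\eps}).
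\end{equation}
This proves the first claim of Lemma~\ref{le:positive}. In the same way,
\begin{equation}\label{eq:hs}
\esp_t\|G(t+iw)\|_2^2\lesssim\frac{|\mathcal O|}{w|J|}+N\lesssim\frac{N^\eps\nu^2}\ell.
\end{equation}

\begin{Le}\label{le:dual}
One can choose $c_*$ so that the following holds. On $\Omega$, if $\sum_x(1-\chi_x)\le3N^{1-\eps}$, then
\[
\langle g,\chi g\rangle\ge2c_*N,\qquad Q^Tg=0,\qquad PQ=P.
\]
\end{Le}

\begin{proof}
For $j\notin\mathcal O$, \eqref{eq:small} gives $\re(t+i\theta-\lambda_j)^{-1}\ge c$. So $g_x\ge c-2\theta^{-1}\sum_{j\in\mathcal O}u_j(x)^2$. As $|\mathcal O|/\theta=o(N)$, we have $g_x\ge c/2$ for all but $o(N)$ vertices. This gives the first claim. It implies $\mathcal Pg=0$, hence the second claim. It also implies
\[
\langle u,\mathcal Pu\rangle=\min_{q\in\R}\sum_x\chi_x(u_x-qg_x)^2.
\]

Let $u$ be a unit vector in the range of $\Phi$, and let $q$ attain this minimum. Since $\langle g,\chi g\rangle\gtrsim N$, one has $|q|\lesssim N^{-1/2}$. Let $S=V\cup\{x;\ \chi_x<1/2\}$ and $\tilde u=u-q\car_{S^c}g$. Then $|S|\le7N^{1-\eps}$, and $g$ is bounded on $S^c$. For the set $S^*$ of Lemma~\ref{le:uc} and some $c'>0$,
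\[
\|\car_{S^*}(H-t)\tilde u\|\lesssim w+\sqrt{d|S^*|/N}\le N^{-c'}.
\]
By \eqref{eq:semi}, $\|\tilde u\|\ge\|\car_Vu\|\gtrsim1$. So Lemma~\ref{le:uc} gives $\|\car_{S^c}\tilde u\|\ge N^{-o(1)}$. Hence $\langle u,\mathcal Pu\rangle\ge N^{-\eps}$.

It follows that $\mathcal C\ge N^{-\eps}$, so $Q=\mathcal P\Phi\mathcal C^{-1}$. As $P\Phi=P$, we have $P\mathcal P\Phi=P\mathcal C$, and thus $PQ=P$.
\end{proof}

\subsection{The proof of Lemma~\ref{le:positive}}
Let $e,e'$ run over the pairs of distinct vertices. Let $\nabla_e$ denote the value at $A_e=1$ minus the value at $A_e=0$. Suppose that $a_e$ takes values in a Euclidean space and does not depend on $A_e$. Expanding the square gives
\begin{multline}\label{eq:skorohod}
0\le\esp\Big\|\sum_e(A_e-p)a_e\Big\|^2\\
=p(1-p)\sum_e\esp\|a_e\|^2+p^2(1-p)^2\sum_{e\ne e'}\esp\langle\nabla_{e'}a_e,\nabla_ea_{e'}\rangle.
\end{multline}
This is the discrete Skorohod isometry; see e.g.\ \cite{Pr}.

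Fix $t\in J$. For $e=xy$, we take for $a_e$ the value of $\tau_{xy}\Psi_{xy}$ on the graph $\G$ with the edge $e$ absent; it is zero unless $\chi_x\chi_y\ne0$. By \eqref{eq:sup}, $\|a_e\|\lesssim\sqrt d\,\ell^2/N$. The scalar product in \eqref{eq:skorohod} depends neither on $A_e$ nor on $A_{e'}$. Therefore
\begin{equation}\label{eq:pos}
\esp\sum_{\substack{e\ne e'\\A_e=A_{e'}=0}}\langle\nabla_{e'}a_e,\nabla_ea_{e'}\rangle\ge-C\ell^4N.
\end{equation}

\subsubsection{Only light vertices contribute}
Let $\mathcal U=\{x;\ \omega(x)\le3C_1\theta\}$, computed for $H$. Consider a nonzero term in \eqref{eq:pos}. The endpoints of $e$ satisfy $\omega\le2C_1\theta$ for $H$ or for $H+B_{e'}$. Those of $e'$ do so for $H$ or for $H+B_e$.

By Lemma~\ref{le:edge}(1), adding or erasing an edge with light endpoints changes $\omega$ at these endpoints by $o(\theta)$. So, for one of the four matrices $H$, $H+B_e$, $H+B_{e'}$, $H+B_e+B_{e'}$, the endpoints of both edges satisfy $\omega\le(2C_1+o(1))\theta$. Erasing the edges one at a time and using the lemma again, we find that $e,e'\subset\mathcal U$.

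For $x,y\in\mathcal U$, let $Z^{xy}=\Psi(H+B_{xy})-\Psi(H)$. By Lemma~\ref{le:edge}(1), $Z^{xy}$ is supported in $\mathcal U\times\mathcal U$. For $X\in\mathrm{Sym}$, define
\[
\mathcal KX=\frac12\sum_{x,y\in\mathcal U}\tau_{xy}X_{xy}Z^{xy}.
\]
Then
\[
[\mathcal K,\mathcal K]=\frac14\sum_{x,y,x',y'\in\mathcal U}\tau_{xy}\tau_{x'y'}\big\langle Z^{x'y'}_{xy},Z^{xy}_{x'y'}\big\rangle.
\]
On $\Omega$, this differs from the sum in \eqref{eq:pos} in two ways.
\begin{itemize}
\item It includes loops, the terms $e=e'$, and edges of $\G$. These are $O(dN^3)$ terms, each $O(d\ell^4/N^2)$ by \eqref{eq:sup}.
\item It omits the term $(\tau'_{xy}-\tau_{xy})\Psi'_{xy}$ from $\nabla_{e'}a_e$. For fixed $e'$, the sum of the norms of these terms over $e=xy$ is $O(\ell^2)$, by Lemma~\ref{le:edge}(2) and \eqref{eq:sup}. The total error is $O(N^2\cdot\ell^2\cdot\sqrt d\,\ell^2/N)$.
\end{itemize}
By \eqref{eq:sup}, the complement of $\Omega$ is negligible. So \eqref{eq:pos} and \eqref{eq:scales} give
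\begin{equation}\label{eq:KK}
\esp[\mathcal K,\mathcal K]\ge-\ell^5N\ge-\nu^2.
\end{equation}

\subsubsection{Comparison with $L$}
We work on $\Omega$. If $\sum_x(1-\chi_x)>3N^{1-\eps}$, then $\zeta_*$ vanishes for $H$ and for all $H+B_{xy}$ with $x,y\in\mathcal U$, by Lemma~\ref{le:edge}(2). In this case $[\mathcal K,\mathcal K]=\zeta_*^2[L,L]=0$. We may thus assume that Lemma~\ref{le:dual} applies.

Set $\mathcal QX=QXQ^T$ and $\mathcal DX=\diag(Xg)/\sqrt d$. For $X\in\mathrm{Sym}$ supported in $\mathcal U\times\mathcal U$, the definition of $\tilde B_{xy}$ gives
\[
\frac12\sum_{x,y}\tau_{xy}X_{xy}\tilde B_{xy}=X+\mathcal DX.
\]
By Lemma~\ref{le:edge}(3), on such matrices,
\[
\mathcal K=\zeta_*\mathcal QL(1+\mathcal D)+\mathcal E,\qquad\mathcal EX=\frac12\sum_{x,y\in\mathcal U}\tau_{xy}X_{xy}\mathcal E_{xy}.
\]
The values of $\mathcal Q$ and $\mathcal E$ are supported in $\mathcal U\times\mathcal U$. Moreover, $\mathcal D\mathcal Q=0$ because $Q^Tg=0$. By cyclicity of the trace,
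\begin{equation}\label{eq:expand}
[\mathcal K,\mathcal K]=\zeta_*^2[L\mathcal Q,L\mathcal Q]+2\zeta_*[\mathcal QL,(1+\mathcal D)\mathcal E]+[\mathcal E,\mathcal E].
\end{equation}

By \eqref{eq:light}, $\sum_{x,y\in\mathcal U}r_{xy}^2\lesssim N$. So Lemma~\ref{le:edge}(3) gives $\|\mathcal E\|_2^2\lesssim dN^{2+6\eps}\theta^2$, that is, $\|\mathcal E\|_2\le N^{6\eps}\nu$.

Next, let $H'=H+B_{xy}$. Lemmas~\ref{le:edge}(2) and~\ref{le:dual} give $\langle g',\chi'g'\rangle\ge c_*N$, so $\Psi'g'=0$. Thus $\mathcal E_{xy}g=\Psi'(g-g')$, which has norm $O(\ell^2/\sqrt N)$ by \eqref{eq:sup}. Hence $\|\mathcal D\mathcal E\|_2^2\lesssim\ell^4N\le\nu^2$.

Since $\|\mathcal Q\|\le N^{2\eps}$ and $\|L\|_2\lesssim N^{10\eps}\nu$, the last two terms of \eqref{eq:expand} are $O(N^{18\eps}\nu^2)$.

Finally, $PQ=P$ gives $\mathcal J\mathcal Q=\mathcal J$, so $L\mathcal Q-L=L(1-\mathcal J)(\mathcal Q-1)$. By Lemma~\ref{le:trace},
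\[
\|L\mathcal Q-L\|_2^2\lesssim N^{4\eps}\ell\,\|G(t+iw)\|_2^2.
\]
By \eqref{eq:hs}, the average of the right-hand side over $t$ is $O(N^{5\eps}\nu^2)$. We conclude that, on $\Omega$,
\[
\esp_t\big|[\mathcal K,\mathcal K]-\zeta_*^2[L,L]\big|\lesssim N^{18\eps}\nu^2=o(\ell\nu^2).
\]
Both terms are always $O(N^3)$, so the complement of $\Omega$ is negligible. With \eqref{eq:KK}, this proves Lemma~\ref{le:positive}.\qed

\section{The proof of Theorem~\ref{th:main}}\label{sec:main}

\subsection{The case $\rho<1/2$}
Let $\varphi\ge0$ be continuous with compact support. As in \cite{Kl}, we compute the first two moments of the Laplace functional $\esp_t\,e^{-\langle\Xi(t),\varphi\rangle}$.

Theorem~\ref{th:poisson} holds along arbitrary sequences. It is therefore uniform over $t,t'\in J$ with $|t-t'|\ge N^{-\rho/2}$, and the other pairs form a proportion $o(1)$ of $J^2$. Hence the functional converges in $L^2$ to $\exp(-\int(1-e^{-\varphi}))$. Taking a countable convergence determining family of functions $\varphi$ proves part (1).\qed

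\subsection{The case $\rho>1/2$}
Write $\nu=\nu(E)$. We need

\begin{Le}\label{le:density}
The expected numbers of eigenvalues of $H$ in $J$ and in $[E-d^{-2},E+2d^{-2}]$ are both $\asymp\nu|J|$.
\end{Le}

\begin{proof}
Let $|t-E|\le4d^{-2}$, $\eta=N^{-3\delta}$ and $z=t+i\eta$. Set
\[
\Sigma(t)=\sum_{x\in V}\eta\,|\im G_{xx}(z)|=\sum_j\frac{\eta^2\,\|\car_Vu_j\|^2}{(\lambda_j-t)^2+\eta^2}.
\]
We first show that $\esp\,\Sigma(t)\asymp\nu\eta$. We use the notation of section~\ref{sec:llt}, where primes refer to $\G^1$. Condition on $\G^1$, assumed to satisfy the conclusions of section~\ref{sec:graph} and Lemma~\ref{le:llt}, and on $D_1=k\in[ad,C_0d]$.

With $h=H\delta_1$, one has $1/G_{11}(z)=z-h^TG'(z)h$. Moreover $G'(z)=R'+O(\eta)+X$, where $X$ has rank at most $2N^{\rho+\delta}$ and norm at most $2/\eta$. So the conditional mean of $|Z|+|h^TXh|$ is
\[
O\big(dN^{-1/2}+d\|X\|_1/N\big)=O(N^{-8\delta}).
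\]
Outside an event of probability $O(N^{-5\delta})$, we thus have $1/G_{11}(z)=t-Y+O(\eta)$. As $\im(1/G_{11}(z))\ge\eta$, this gives
\[
\eta\,|\im G_{11}(z)|\asymp\frac{\eta^2}{(t-Y)^2+\eta^2}.
\]
The left-hand side is always at most $1$. The exceptional event and the event $|t-Y|>1/d$ contribute $O(N^{\rho+\delta}(N^{-5\delta}+d^2\eta^2))=o(\nu\eta)$ to $\esp\,\Sigma(t)$. Up to $O(d^2/N)$ in total variation, $dY$ is distributed as $X_k$. So the remaining contribution is $\asymp\nu\eta$, by Lemma~\ref{le:llt} and \eqref{eq:sum}.

By \eqref{eq:semi}, the expected number of eigenvalues in $[t-\eta,t+\eta]$ is therefore $O(\nu\eta)$. This gives the upper bounds.

It also shows that the eigenvalues with $L\eta\le|\lambda_j-t|\le d^{-2}$ contribute $O(\nu\eta/L)$ to $\esp\,\Sigma(t)$, for $t\in J$. Those further away contribute at most $d^4\eta^2\,\esp|V|=o(\nu\eta)$. For $L$ large and fixed, $[t-L\eta,t+L\eta]$ thus contains $\gtrsim\nu\eta$ eigenvalues on average. This gives the lower bounds.
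\end{proof}

Suppose that $\Xi(t)$, with $t$ uniform in $J$ and independent of $\G$, converges in law to the Poisson process along a subsequence. In \eqref{eq:Xi} we may replace $\nu(t)$ by $\nu$. For small $\gamma$ and $L>1$, consider the event that
\begin{itemize}
\item exactly two points lie in $[-1,1]$, with midpoint in $(-\frac12,\frac12)$ and gap in $(\gamma,2\gamma)$;
\item the sum of $x^{-2}$ over the points with $1<|x|<L$ is less than $4$.
\end{itemize}
For the Poisson process, this event has a null boundary and probability at least $e^{-2}\gamma/2$.

By Lemma~\ref{le:density} and integration in $t$, the sum of $x^{-2}$ over the points of $\Xi(t)$ with $|x|\ge L$ has mean $O(1/L+Nd^4/\nu^2)$. Choose $L$ large depending on $\gamma$. Then, for large $N$ in the subsequence, with probability at least $e^{-2}\gamma/4$, the event above occurs and this last sum is at most $1$.

In that case there is $j$ with $|c_j-t|\le1/(2\nu)$, $\gamma\le s_j\le2\gamma$ and $Y_j\le20$. By Theorem~\ref{th:repulsion}, this has probability at most $C_{20}\gamma^2+o(1)$. For small $\gamma$ this is a contradiction, which proves part (2).\qed

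\end{document}
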